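\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\def\g{\mathbf{g}}
\def\m{\mathbf{m}}
\def\D{\mathbf{D}}
\def\Ric{\mathbf{Ric}}
\def\Lb{\underline{L}}
\def\chib{\underline{\chi}}
\def\pa{\partial}
\def\pb{\overline{\partial}}
\def\ep{\varepsilon}
\def\de{\delta}
\def\si{\sigma}
\def\les{\lesssim}
\def\MM{\mathfrak{M}}
\def\EE{\mathfrak{E}}
\def\rr{\mathfrak{r}}
\def\dk{\mathfrak{d}}
\def\Sy{\mathcal{S}}
\def\CC{\mathcal{C}}
\def\NN{\mathcal{N}}
\def\UU{\mathcal{U}}
\def\VV{\mathcal{V}}
\def\Err{\mathrm{Err}}
\def\app{\mathrm{app}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sdiv}{div}
\title{Formation of trapped surfaces near extremal Kerr\\ and a generic third law for the Einstein vacuum equations}
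\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove a generic form of the third law of black hole mechanics for the Einstein vacuum equations in $3+1$ dimensions, with no symmetry or smallness assumption. Precisely, the asymptotically flat data whose developments approach an extremal Kerr black hole are nowhere dense in the finite-energy Sobolev topology of every order $s\geq6$. Convergence to Kerr is required only along a sequence of incoming null cones, and only away from the horizon. The proof rests on a trapped surface formation theorem: a smooth pulse of arbitrarily small size $\ep$, added to such data, traps a sphere whose area exceeds the final horizon area by a fixed multiple of $\ep$. If the black hole could always return to extremality, repeated pulses would produce unbounded area from bounded energy.

\medskip
\noindent\textbf{Keywords.} Extremal Kerr, third law, trapped surface formation, short pulse, semi-global existence, constraint equations.
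\end{abstract}
\tableofcontents

\section{Introduction}
Christodoulou \cite{Chr} showed that a strong pulse of gravitational radiation creates a trapped surface. Shen--Wan \cite{SW} obtained such a result for charged matter without symmetry, in a regime where the charge is small compared with the mass. The other end of the parameter range, where the black hole is extremal, is the subject of the third law of black hole mechanics. That law has been disproved by carefully tuned examples, which leaves the question of whether extremal black holes are at least exceptional. We use trapped surface formation to show that in vacuum they are, in the finite-energy Sobolev topologies.

\subsection{Einstein vacuum equations and the Kerr family}
We consider the system of \cite{SW} with the matter fields set to zero,
\begin{equation}\label{EVE}
\Ric(\g)=0.
\end{equation}
Its expected black hole final states are the Kerr metrics $\g_{M,a}$ with $0\leq a\leq M$. Their horizon radius, horizon area and surface gravity are
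\begin{equation}\label{kerrpar}
r_+=M+\sqrt{M^2-a^2},\qquad A(M,a)=8\pi Mr_+,\qquad \kappa=\frac{\sqrt{M^2-a^2}}{2Mr_+}.
\end{equation}
The black hole is \emph{extremal} if $a=M$, that is, if its temperature $\kappa/2\pi$ vanishes. The subextremal members are nonlinearly stable: see \cite{DHRT,KS} for zero and small rotation, and the recent preprints \cite{Hintz,Sz} for the whole range $a<M$.

\subsection{Trapped surface formation}
The short pulse method of \cite{Chr} was enlarged by Klainerman--Rodnianski \cite{KR}, made scale-critical by An--Luk \cite{AL} and An \cite{An}, and carried over to the Einstein--Maxwell--charged scalar field system in \cite{SW}. In these works the pulse enters a flat region and is large in high Sobolev norms. Our pulse is arbitrarily small in those norms, but it must cross a large dynamical spacetime about which very little is known.

\subsection{The third law}
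\subsubsection{Counterexamples}
Bardeen--Carter--Hawking \cite{BCH} and Israel \cite{Is} proposed that a black hole cannot become extremal in finite time. Kehle--Unger \cite{KU} disproved this for the spherically symmetric Einstein--Maxwell--charged scalar field system, and later found extremal black holes on the threshold of collapse for charged Vlasov matter \cite{KU2}. In vacuum, there are numerical counterexamples in five dimensions \cite{CGRS}, and a preprint of Czimek \cite{Cz} constructs spacetimes of finite regularity in which an extremal Kerr black hole forms.

\subsubsection{The generic formulation}
Asymptotically extremal black holes are conjectured to form a set of positive codimension; see \cite[Section IV.2]{DHRT}, \cite[Section 1.4.5]{KU} and the essay \cite{Da}, which also considers that this picture may fail. The closest result is due to Angelopoulos--Kehle--Unger \cite{AKU}. For the spherically symmetric Einstein--Maxwell--neutral scalar field system, near Reissner--Nordstr\"om, they show that the asymptotically extremal solutions form a $C^1$ hypersurface. Their proof requires a complete stability theory.

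No such theory exists for extremal Kerr, whose horizon carries the instabilities of Aretakis \cite{Ar} and Gajic \cite{Ga}. To our knowledge, it had not been excluded that a whole open set of vacuum data converges to extremal Kerr, and no non-genericity theorem was available outside spherical symmetry.

\subsection{Rough versions of the main theorems}
The phrase ``approaches Kerr'' is made precise in Definition \ref{dfapp}. The finite-energy $H^s$ topology measures $\pa\bar g$ and $k$ in $H^s$, where $(\bar g,k)$ are the initial data.
\begin{thm}[Generic third law (first version)]\label{rough1}
Let $s\geq6$. In the space of smooth asymptotically flat vacuum data with the finite-energy $H^s$ topology, the data which approach an extremal Kerr black hole form a nowhere dense set. Moreover, every ball of small radius $\rr$ around such data contains a nonempty open set on which every final Kerr state has $\kappa\gtrsim\rr^2$.
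\end{thm}
\begin{thm}[Trapping by weak pulses (first version)]\label{rough2}
Suppose that vacuum data approach extremal Kerr with mass $M$. For every small $\ep>0$ there are vacuum data at distance $O(\ep)$ from them, and equal to them on any prescribed compact set, whose development contains a trapped sphere of area at least $8\pi M^2+c\ep$.
\end{thm}
The precise statements are Theorems \ref{main} and \ref{M1}. In Theorem \ref{rough2}, the constants depend only on $s$, a lower bound for $M$ and an upper bound for the ADM energy. This uniformity is essential.

\subsection{Main difficulty and new ingredients}
\subsubsection{Area against energy}
By \eqref{kerrpar}, adding mass $\ep^2$ to extremal Kerr at fixed angular momentum raises the area by a multiple of $\ep$. This square-root law was seen dynamically in spherical symmetry in \cite{MRT,AKU}. It does not by itself give Theorem \ref{rough1}, because we have no control after the pulse has passed, and the black hole might become extremal again.

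We therefore suppose that it always can, and repeat the pulse $J$ times. Pulses placed far apart are almost orthogonal, so the data move by $O(\sqrt J\ep)$, while the final area grows by a multiple of $J\ep$. For $\ep^{-1}\ll J\ll\ep^{-2}$ the final black hole is heavier than the whole spacetime, which is impossible.

\subsubsection{Trapping mechanism}
Just outside a degenerate horizon, at distance $\si$, there is a sphere with excess area of order $\si$ and outgoing expansion only $O(\si^2)$. A pulse of amplitude $\ep$ and width $\de$ lowers the expansion by a multiple of $\ep^2\de$, so we may take $\si\simeq\ep\de^{1/2}$. The argument stays at positive distance from the horizon and never meets the horizon instabilities.

\subsubsection{Estimates independent of the arrival time}
The pulse must arrive after the background has settled, and we have no bound on that time. We thus need a semi-global existence theorem which is uniform in the distance travelled. It combines a progressive wave expansion \cite{Fr} with a ghost weight \cite{Al}. The one non-integrable interaction, identified by Lindblad--Rodnianski \cite{LR}, is cancelled by a gauge source, an idea also used by Huneau \cite{Hu}. To attach the pulse to the Cauchy data without changing their interior, we use the conic operators of Mao--Tao \cite{MT} and Mao--Oh--Tao \cite{MOT}.

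\subsubsection{Comparison of areas}
We record the gain in area in a compact configuration, called a barrier, which survives small changes of the data. Its area bounds that of any final Kerr state from below. This is a variant of Hawking's area theorem \cite{HE}, in the spirit of the light-sheet comparison in \cite{EW}. It uses neither an event horizon nor cosmic censorship.

\subsection{Discussion of the scope}
Our topology controls any number of derivatives but has no growing spatial weights. The proof needs this, since the pulses are placed arbitrarily far out. We do not prove non-genericity in weighted topologies, nor the codimension-one conjecture, and we do not treat matter. We also make no claim that generic data settle down: the theorem restricts the final state of those that do, in the sense of Definition \ref{dfapp}.

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{secsetup} contains the definitions.
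\item Section \ref{secmain} states the main theorem and deduces it from three intermediate results.
\item Section \ref{seccon} solves the constraint equations in the outward direction.
\item Sections \ref{secsemi} and \ref{sectrap} propagate the pulse and show that it traps.
\item Section \ref{secdata} builds the perturbed data and their barrier.
\item Section \ref{secbar} proves that barriers are stable and bound the final area.
\item Appendix \ref{appkerr} constructs the incoming null cones of Kerr.
\end{itemize}

\section{Geometric setup}\label{secsetup}
\subsection{Initial data}
Let $\overline\Sigma$ be a connected $3$--manifold with compact, possibly empty, boundary, which is the union of a compact set and an end $\{y\in\mathbb R^3:|y|\geq1\}$. The main example is $\mathbb R^3$. Let $\Sigma$ be its interior, and let $e$ be a metric which is Euclidean on the end. A \emph{radial graph} is a surface $\{|y|=\varrho(y/|y|)\}$ in the end.

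Fix $\tau\in(\frac34,1)$. We denote by $\MM$ the set of smooth solutions $\Psi=(\bar g,k)$ of the vacuum constraints on $\overline\Sigma$ such that $q:=\bar g-e$ and $k$ satisfy
\begin{equation}\label{AF}
|\pa^\alpha q|+|y||\pa^\alpha k|\leq C_\alpha|y|^{-\tau-|\alpha|}\qquad\mbox{for all }\alpha.
\end{equation}
The ADM energy is denoted by $E(\Psi)$. The \emph{development} of $\Psi$ is its maximal globally hyperbolic development $(\mathcal M,\g)$, with Cauchy surface $\Sigma$.

On the end we identify data with the pair $U=(q,k)$ and put $\dk U:=(\pa q,k)$. The constraint operator has the form
\begin{equation}\label{conform}
\CC(U):=\big(R_{\bar g}-|k|^2+(\tr k)^2,\ \sdiv k-d\tr k\big)=\mathcal LU+\pa\mathcal A(U)+\mathcal B(U),
\end{equation}
where
$$\mathcal LU=\big(\pa_i\pa_j(q_{ij}-e_{ij}\tr_eq),\ \pa_i(k_{ij}-e_{ij}\tr_ek)\big).$$
Here $\mathcal A$ is bilinear in $(q,\dk U)$ and $\mathcal B$ is quadratic in $\dk U$, both with coefficients depending smoothly on $q$.

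\subsection{Incoming null cones of Kerr}
Let $(V,r,\omega)$, $\omega\in\mathbb S^2$, be ingoing Kerr coordinates, with polar angle $\vartheta$. Put $\Delta=r^2-2Mr+a^2$ and $\rho^2=r^2+a^2\cos^2\vartheta$. We use an optical function $v=V+G(r,\omega)$ and the Cartesian coordinates
$$t:=v-r,\qquad x:=r\omega,\qquad \m:=-dt^2+dx^2.$$
We write $\Sy^{-j}$ for the $t$--independent tensors whose Cartesian components are $r^{-j}$ times functions of $(1/r,\omega,a)$ which are smooth up to $r=\infty$. The next lemma is stated for $M=1$; other masses follow by scaling.
\begin{lem}\label{kerr}
There are $r_0\in(\frac12,1)$ and an axisymmetric $G\in\Sy^{-1}$ such that, for all $a\in[0,1]$, the function $v$ is optical for $\g_K:=\g_{1,a}$ on $r\geq r_0$. The following hold uniformly in $a$.
\begin{enumerate}
\item We have $\g_K-\m\in\Sy^{-1}$, $\rho^2\g_K^{rr}=\Delta$ and $Q:=\rho^2\g_K^{vr}\simeq r^2$. The gradient of $t$ is timelike.
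\item The generator $\Lb:=-\D v$ of the cones $v=\mathrm{const}$ has expansion $\sdiv\Lb\simeq-r^{-1}$.
\item On $r>r_+$, the function $r_*:=G+\int(r^2+a^2)\Delta^{-1}dr$ satisfies $\pa_rr_*=Q/\Delta$. The spheres $S_{v,\ell}$ on which $v$ is constant and $r_*=\ell$ have outgoing expansion $0<\tr\chi\les\Delta r^{-3}$, with respect to the null normal $L$ with $Lv=1$.
\end{enumerate}
\end{lem}
\begin{proof}
This is the foliation of Pretorius--Israel \cite{PI}. A proof covering $a=1$ is given in Appendix \ref{appkerr}.
\end{proof}
As $\ell\to-\infty$, the sphere $S_{v,\ell}$ slides along its cone to the horizon. Hence $|S_{v,\ell}|\to A(M,a)$.

\subsection{Convergence to Kerr}
Let $Z$ range over $\pa_t$, $\pa_{x^i}$ and the rotations $\Omega_{ij}=x^i\pa_j-x^j\pa_i$, acting on Cartesian components. Fix $\eta:=\frac1{20}$.
\begin{df}\label{dfapp}
We say that $\Psi\in\MM$ \emph{approaches} $\g_{M,a}$, with $M>0$, if its development contains a sequence of regions with time-oriented charts
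$$\mathcal D_n=\{|v|\leq M,\ r\geq r_n,\ t\geq-T_n\},\qquad r_n\downarrow r_+,\quad T_n\to\infty,$$
which have the following properties.
\begin{itemize}
\item[(K1)] The function $v=t+r$ is optical for $\g$. For every $N$ and every $r'>r_+$, the tensor $H:=\g^{-1}-\g_{M,a}^{-1}$ satisfies on $\mathcal D_n\cap\{r\geq r'\}$
$$\sup\, r^{\frac34}\sum_{|I|\leq N}|Z^IH|\to0,\qquad \sum_{|I|\leq N}|\pa Z^IH|\leq b_n(t),\qquad\int\langle t\rangle^{\eta}b_n(t)\,dt\to0,$$
for some functions $b_n$, as $n\to\infty$.
\item[(K2)] For some $\ell_0$ independent of $n$, all spheres $S_{v,\ell}\subset\mathcal D_n$ with $\ell\geq\ell_0$ satisfy $\tr\chib<0<\tr\chi$.
\item[(K3)] The \emph{shell} $\Sigma\cap\mathcal D_n$ is the region between two radial graphs, on which $v=-M$ and $v=M$. For some $C$ independent of $n$, we have on the shell
$$\pa_{|y|}v\geq C^{-1},\quad C^{-1}T_n\leq|y|\leq CT_n,\quad C^{-1}T_n\leq r\leq\tfrac12T_n,\quad M\nu(t)\leq E(\Psi)+o(1),$$
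where $\nu$ is the future unit normal of $\Sigma$.
\item[(K4)] For each $n$, the function $v$ extends from $\mathcal D_n\cap J^+(\Sigma)$ to a function on $J^+(\Sigma)$ which is nondecreasing along future causal curves, and is at least $M$ on the part of the end outside the shell.
\end{itemize}
We denote by $\EE$ the set of $\Psi\in\MM$ which approach $\g_{M,M}$ for some $M$.
\end{df}
\begin{rk}
Each $\mathcal D_n$ is a neighborhood of a late incoming light cone, followed back beyond $\Sigma$. It has its own chart, adapted to the rest frame of the final black hole and translated in time. Thus recoil is allowed, and nothing is assumed on the horizon.

Condition (K1) leaves room for outgoing radiation. If the cone has advanced time $T\simeq T_n$ before translation, and $|\pa Z^IH|\les r^{-1}\langle u\rangle^{-1/2}$ with $u=T-2r$, then the integral is $O(T^{\eta-1/2})$. Condition (K2) says that large spheres are untrapped, and (K4) says that $v$ is an advanced time. In (K3), $\nu(t)$ is the Lorentz factor of the final black hole, so the last inequality expresses the Bondi energy loss. Since $\nu(t)\geq1-o(1)$, it gives
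\begin{equation}\label{MleE}
M\leq E(\Psi).
\end{equation}
All four conditions hold with $H=0$ if the exterior of the event horizon is exactly Kerr after some advanced time and $\Sigma$ is a Boyer--Lindquist slice near infinity. We do not discuss the passage from the particular gauges of \cite{DHRT,KS,Hintz,Sz} to this one.
\end{rk}
For fixed $r'$ and large $n$, the function $r$ decreases to the future along the generators of each cone $v=\mathrm{const}$ in $r\geq r'$. The sphere in which $\Sigma$ cuts the cone is transversal to the generators, so each generator crosses $\Sigma$ exactly once. In particular, the points of $\mathcal D_n$ with $r>T_n/2$ lie in the past of $\Sigma$.

\subsection{Trapping spheres and barriers}
\begin{df}
A spacelike sphere $S$ is \emph{trapping} if each of its future normal null geodesics is free of focal points on an affine interval $[0,\lambda_0]$ and has negative expansion at $\lambda_0$, where the endpoint depends continuously on the geodesic.
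\end{df}
\begin{df}\label{dfbar}
A \emph{barrier of area $A$} consists of a smooth embedded hypersurface $\NN\cong[0,1]\times\mathbb S^2$ in $J^+(\Sigma)$ and an area form $d\mu$ on $\mathbb S^2$ of total mass $A$, with the following properties.
\begin{itemize}
\item[(B1)] $\NN$ is spacelike and acausal, $S:=\{0\}\times\mathbb S^2$ is trapping, and $\{1\}\times\mathbb S^2$ is a radial graph in $\Sigma$.
\item[(B2)] Let $\pi_1:\NN\to\mathbb S^2$ be the projection. On the closed part of the end outside the graph, let $\pi_2$ be the radial projection to the graph followed by $\pi_1$. Let $\mathcal J_i$ be the supremum of $|\pi_i^*d\mu(X,Y)|$ over orthonormal tangent pairs. Then $\mathcal J_1+\mathcal J_2<1$.
\end{itemize}
\end{df}
Rescaling $d\mu$ turns a barrier into one of any smaller positive area.

\section{Main theorem}\label{secmain}
\subsection{Fundamental norms}
For an integer $s\geq6$, the distance between two elements of $\MM$ is measured in the Hilbert norm
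$$\|(q,k)\|_s^2:=\|\langle y\rangle^{-1}q\|_{L^2}^2+\|\pa q\|_{H^s}^2+\|k\|_{H^s}^2,$$
computed with $e$. Here $\langle y\rangle$ is extended to a positive function on $\overline\Sigma$. The norm is finite by \eqref{AF}, and it controls $q$ uniformly in $C^1$. We write $B_s(\Psi,\rr)$ for the open balls of $\MM$.

\subsection{Statement of the main theorem}
\begin{thm}\label{main}
Let $s\geq6$ and $\Psi_0\in\EE$. There are $c,\rr_0>0$ such that, for $0<\rr<\rr_0$, the ball $B_s(\Psi_0,\rr)$ contains a nonempty open set $\mathfrak U$ with the following property. If $\Psi\in\mathfrak U$ approaches $\g_{M,a}$, then
$$\sqrt{1-a^2/M^2}\geq c\,\rr^2\qquad\mbox{and}\qquad\kappa\geq c\,\rr^2.$$
In particular, $\EE$ is nowhere dense in $\MM$, both for each norm $\|\cdot\|_s$ and for the topology generated by all of them.
\end{thm}

\subsection{Main intermediate results}
\begin{thm}\label{M1}
Let $s\geq6$ and $\Lambda\geq1$. There are $c_*,C_*,\ep_*>0$ with the following property. Let $0<\ep\leq\ep_*$, and let $\Psi$ approach $\g_{M,a}$ with
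$$M\geq\Lambda^{-1},\qquad E(\Psi)\leq\Lambda,\qquad\sqrt{1-a^2/M^2}\leq c_*\ep.$$
Then there is a sequence $\Psi^{(n)}\in\MM$ such that:
\begin{enumerate}
\item on any compact subset of $\overline\Sigma$, we have $\Psi^{(n)}=\Psi$ for large $n$;
\item $\|\Psi^{(n)}-\Psi\|_s\leq C_*\ep$;
\item the development of $\Psi^{(n)}$ contains a barrier of area $A(M,a)+c_*\ep$, and a trapped sphere of at least that area.
\end{enumerate}
\end{thm}
The proof occupies Sections \ref{seccon}--\ref{secdata}.
\begin{thm}\label{M2}
For $s\geq6$ and $A>0$, the set of data whose development contains a barrier of area $A$ is open for $\|\cdot\|_s$.
\end{thm}
\begin{thm}\label{M3}
If $\Psi$ approaches $\g_{M,a}$ and its development contains a barrier of area $A$, then $A\leq A(M,a)$.
\end{thm}
These two results are proved in Section \ref{secbar}.

\subsection{Proof of the main theorem}
Let $\Psi_0$ approach $\g_{M_0,M_0}$. For small $\rr_0\leq1$, the metrics in $B_s(\Psi_0,\rr_0)$ are uniformly equivalent to $e$. Integrate the first component of \eqref{conform} over the end. The flux of $\mathcal A$ at infinity vanishes by \eqref{AF}, so $16\pi E$ equals a boundary integral over $|y|=1$ plus $O(\|\dk U\|_{L^2}^2)$. Hence $E\leq\Lambda$ on the ball, for some $\Lambda\geq\max(1,\sqrt2/M_0)$.

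Take the constants of Theorem \ref{M1}, and set
$$\ep:=c'\rr^2,\qquad J:=\left\lceil\frac{16\pi\Lambda^2}{c_*\ep}\right\rceil.$$
For a small $c'$ independent of $\rr$, we have $\ep\leq\ep_*$ and $2JC_*^2\ep^2<\rr^2$. Let $\EE_\ep$ be the set of data which approach some $\g_{M,a}$ with $\sqrt{1-a^2/M^2}\leq c_*\ep$.

Suppose that $\EE_\ep$ is dense in $B_s(\Psi_0,\rr)$. We construct $\Psi_j\in\EE_\ep$ for $0\leq j\leq J$, with corresponding parameters $(M_j,a_j)$, such that
\begin{equation}\label{ind}
A(M_j,a_j)\geq8\pi M_0^2+jc_*\ep,\qquad\|\Psi_j-\Psi_0\|_s^2\leq2jC_*^2\ep^2.
\end{equation}
Assume that $\Psi_j$ is given, with $j<J$. Since $A(M,a)\leq16\pi M^2$, we have $M_j\geq\Lambda^{-1}$, so Theorem \ref{M1} applies. The differences $\Psi_j^{(n)}-\Psi_j$ are bounded and their supports leave every compact set, so they tend weakly to zero. Therefore
$$\|\Psi_j^{(n)}-\Psi_0\|_s^2\leq\|\Psi_j-\Psi_0\|_s^2+C_*^2\ep^2+o(1).$$
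Fix a large $n$. By density and Theorem \ref{M2}, there is $\Psi_{j+1}\in\EE_\ep$ near $\Psi_j^{(n)}$ which satisfies the second inequality of \eqref{ind} and has a barrier of area $A(M_j,a_j)+c_*\ep$. Theorem \ref{M3} gives the first inequality.

At $j=J$ we obtain $16\pi M_J^2>16\pi\Lambda^2$, which contradicts \eqref{MleE}. Thus $\mathfrak U:=B_s(\Psi_0,\rr)\setminus\overline{\EE_\ep}$ is nonempty. It has the stated properties, because $\kappa\geq\sqrt{1-a^2/M^2}/(4M)$ and $M\leq\Lambda$.

Finally, a nonempty open set in any of the stated topologies either misses $\EE$ or contains some ball $B_s(\Psi_0,\rr)$ with $\Psi_0\in\EE$. In both cases it has a nonempty open subset disjoint from $\EE$.\qed

\section{Constraint equations with outward support}\label{seccon}
Fix an integer $K\geq6$ and $C_0\geq1$, and put $\mu:=\tau-\frac12\in(0,\frac12)$. For $R\geq1$, consider a region
$$\UU=\{|y|\geq\varrho(y/|y|)\}\subset\{|y|\geq R/C_0\},\qquad|\nabla\log\varrho|\leq C_0.$$
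Let $Y$ range over one of the two families
\begin{equation}\label{fam}
\{\pa_i,\ R^{-1}y\cdot\pa,\ \Omega_{ij}\},\qquad\{\pa_i,\ R^{-1}y\cdot\pa,\ R^{-1}\Omega_{ij}\}.
\end{equation}
With $w:=\langle y/R\rangle^\mu$, define $[f]_p:=\sum_{|I|\leq K}\|wY^If\|_{L^p(\mathbb R^3)}$.
\begin{prop}\label{solver}
There is $\ep_0>0$, depending only on $K$, $C_0$ and $\tau$, with the following property. Let $U_0=(q_0,k_0)$ be a smooth pair on $\UU$ which satisfies \eqref{AF} and
$$\sum_{|I|\leq K}\left(\|Y^Iq_0\|_{L^\infty(\UU)}+\|Y^I\dk U_0\|_{L^3(\UU)}\right)\leq\ep_0.$$
Let $f=\pa f_1+f_2$ be supported in $\UU$, where $f_1,f_2\in C_c^\infty(\mathbb R^3)$ vanish for $|y|<R/C_0$ and $[f_1]_2+[f_2]_{6/5}\leq\ep_0$. Then there is a smooth pair $U$ on $\mathbb R^3$, supported in $\UU$ and satisfying \eqref{AF}, such that
$$\CC(U_0+U)=\CC(U_0)-f\quad\mbox{on }\UU,\qquad[\dk U]_2\les[f_1]_2+[f_2]_{6/5},$$
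uniformly in $R$.
\end{prop}
\begin{proof}
\emph{Step 1. A right inverse of $\mathcal L$.} We use the conic kernels of \cite{MT,MOT}. For $\psi\in C^\infty(\mathbb S^2)$ with integral one, let
$$\mathsf K^{ij}:=\psi\Big(\frac y{|y|}\Big)\frac{y^iy^j}{|y|^3},\qquad X^i:=\pa_j\mathsf K^{ij}=\psi\Big(\frac y{|y|}\Big)\frac{y^i}{|y|^3},\qquad\mathsf L^{ij}_k:=X^i\de^j_k+X^j\de^i_k-\pa_k\mathsf K^{ij}.$$
Then $\pa_iX^i$ is the Dirac mass $\de_0$. Hence $\pa_i\pa_j\mathsf K^{ij}=\de_0$ and $\pa_i\mathsf L^{ij}_k=\de^j_k\de_0$. Since $q\mapsto q-e\tr_eq$ is invertible, convolution with these kernels gives a right inverse of $\mathcal L$.

A ray issuing from $y\in\UU$, at an angle less than $\arctan(1/C_0)$ to $y$, stays in $\UU$, because $\log|y|-\log\varrho$ increases along it. Take a fine partition of unity $\zeta_l$ on $\mathbb S^2$, extended homogeneously. Apply to $\zeta_lf$ the inverse whose $\psi$ is supported in $\operatorname{supp}\zeta_l$, and sum over $l$. This gives a right inverse $\mathbf S$ of $\mathcal L$ which preserves support in $\UU$. It satisfies $\dk\mathbf Sf=\sum_l\mathsf E_l*(\zeta_lf)$, with kernels $\mathsf E_l$ homogeneous of degree $-2$ and smooth away from $0$.

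\emph{Step 2. Linear estimate.} For any such kernel $\mathsf E$,
$$\|w\,\mathsf E*f\|_{L^2}\les\min\big(\|wf\|_{L^{6/5}},\ \|w|y|f\|_{L^2}\big),\qquad\|w\,\pa\mathsf E*f\|_{L^2}\les\|wf\|_{L^2}.$$
For the weights $1$ and $|y|^\mu$, these are the Stein--Weiss inequality \cite{StW} and the weighted singular integral bound \cite{St}, which apply since $0<\mu<\frac12$. They follow for $w\simeq1+R^{-\mu}|y|^\mu$ by addition.

Commuting a rotation or a dilation through $\mathsf E*(\zeta\,\cdot)$ produces operators of the same form. Commuting a translation lowers the homogeneity of $\zeta$, which is harmless on $|y|\geq1/C_0$. Also $[Y,\pa]$ is a bounded constant combination of translations. Writing $\zeta\pa f_1=\pa(\zeta f_1)-(\pa\zeta)f_1$, we obtain
\begin{equation}\label{Sest}
[\dk\mathbf S(\pa f_1+f_2)]_2\les[f_1]_2+[f_2]_{6/5}.
\end{equation}
For every $I$, the top-order part of $Y^I\dk\mathbf S(\pa f_1+f_2)$ is $\dk\mathbf S(\pa Y^If_1+Y^If_2)$. Its estimate has a constant independent of $I$.

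\emph{Step 3. Iteration.} Starting from $U=0$, iterate
$$U\longmapsto-\mathbf S\Big(f+\pa\big(\mathcal A(U_0+U)-\mathcal A(U_0)\big)+\mathcal B(U_0+U)-\mathcal B(U_0)\Big).$$
The Sobolev and Hardy inequalities give $[q]_6\les[\dk U]_2$. For $|I|\leq K-2$, they also bound $Y^Iq$ in $L^\infty$ and $Y^I\dk U$ in $L^3\cap L^\infty$. In each product, we put the weight on the factor of highest order among those coming from $U$. This factor lies in $L^2$ if it comes from $\dk U$, and in $L^6$ if it comes from $q$. We then use
$$L^2\cdot L^\infty+L^6\cdot L^3\subset L^2\quad\mbox{for }\mathcal A,\qquad L^2\cdot L^3+L^6\cdot L^3\cdot L^3\subset L^{6/5}\quad\mbox{for }\mathcal B.$$
The two differences are thus $O\big((\ep_0+[\dk U]_2)[\dk U]_2\big)$ in $[\cdot]_2$ and $[\cdot]_{6/5}$ respectively, with the corresponding Lipschitz bounds. By \eqref{Sest}, the iteration converges to a solution with the stated estimate.

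\emph{Step 4. Smoothness and decay.} Let $K'>K$, and suppose that the iterates are bounded up to order $K'-1$. In the estimate at order $K'$, the terms with $K'$ vector fields on one factor of $U$ have coefficient $O(\ep_0)$, independently of $K'$. The remaining terms are bounded by the induction hypothesis and \eqref{AF} for $U_0$. So the iterates are bounded at every order. For large $|y|$, the fields $Y$ span $|y|\pa$ with constants depending on $R$. The Sobolev inequality on dyadic annuli gives $|\pa^\alpha\dk U|\leq C_\alpha|y|^{-\frac32-\mu-|\alpha|}$. Since $q\in L^6$, this implies \eqref{AF}.
\end{proof}

\section{Semi-global existence}\label{secsemi}
\subsection{Key parameters}
We begin the proof of Theorem \ref{M1}. Since $\Lambda^{-1}\leq M\leq\Lambda$, we may rescale to $M=1$. This changes norms and areas by factors depending only on $s$ and $\Lambda$. Put $N:=s+5$. We choose small constants $c_1$, $\de$ and $\ep_*$, in this order and depending only on $s$. For $\ep\leq\ep_*$ we set
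\begin{equation}\label{par}
\si:=c_1\ep\de^{\frac12},\qquad\mbox{so that}\quad\ep\de\ll\si\ll\ep.
\end{equation}
By the choice of $c_*$, we may assume $\sqrt{1-a^2}\leq\si/100$. Last of all we take $n$ large, and write $T=T_n$.

In this section and the next, $\les$ and $O(\cdot)$ involve constants depending only on $s$, while $C_\de$ may also depend on $\de$. The symbol $o(1)$ refers to $n\to\infty$ with $\Psi$, $\de$ and $\ep$ fixed. Define
\begin{align*}
f(t)&:=\de-\tfrac\de4(r_0/|t|)^\eta,\\
\mathcal W&:=\{-T\leq t\leq-r_0,\ 0\leq v\leq f(t)\},\\
\VV&:=\mathcal W\cap\left\{r\geq1+\tfrac\si{10}(2+v)\right\}.
\end{align*}
On $\mathcal W$ we have $\frac34\de\leq f\leq\de$ and $r\simeq|t|$. Its slices $\mathcal W_t$ at fixed $t$ are spherical shells of width at most $\de$.

To work on all of $\mathcal W$, we multiply $H$ by a function of $r$ which vanishes for $r\leq1+\si/20$ and equals $1$ for $r\geq1+\si/10$. In this section, $\g$ denotes the resulting metric on $r\geq r_0$. It is unchanged near $\VV$, and it satisfies (K1) on all of $r\geq r_0$. We use (K1) with $N+4$ derivatives, and may assume $b_n\les|t|^{-3/4}$. The Christoffel symbols $\Gamma$ of $\g$ then satisfy
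\begin{equation}\label{Gam}
|Z^I(\g-\m)|\les r^{-\frac34},\qquad|Z^I\Gamma|\les r^{-2}+b_n,\qquad|I|\leq N+2.
\end{equation}

Let $\xi:=dv$. The derivatives $\pb_\alpha:=\pa_\alpha-\xi_\alpha\pa_t$ are tangent to the cones. For a symmetric tensor $B$,
\begin{equation}\label{nullform}
B(\xi,\xi)=0\quad\Longrightarrow\quad B^{\alpha\beta}\pa_\alpha\pa_\beta=B^{\alpha\beta}\big(\xi_\alpha\pb_\beta\pa_t+\pb_\alpha\pa_\beta\big).
\end{equation}

\subsection{Reduced equations}
Let $\g'=\g+h$ have connection $\D'$, and define
\begin{align*}
W(h)_\mu&:=\g'^{\alpha\beta}\big(\D_\alpha h_{\beta\mu}-\tfrac12\D_\mu h_{\alpha\beta}\big),\\
\mathcal Q(h)_{\mu\nu}&:=-2\Ric(\g')_{\mu\nu}+2\Ric(\g)_{\mu\nu}+\D'_\mu W_\nu+\D'_\nu W_\mu.
\end{align*}
The Ricci--DeTurck identity \cite[Lemma 2.1]{Shi}, which holds in any signature, reads
\begin{equation}\label{deturck}
\mathcal Q(h)=\g'^{\alpha\beta}\D_\alpha\D_\beta h+\mathcal R(h)+\mathcal F.
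\end{equation}
Here $\mathcal R(h)$ is linear in the curvature of $\g$, smooth in $h$, and zero at $h=0$, while
\begin{align*}
\mathcal F_{\mu\nu}=\g'^{\alpha\beta}\g'^{\gamma\lambda}\big(&\tfrac12\D_\mu h_{\alpha\gamma}\D_\nu h_{\beta\lambda}+\D_\alpha h_{\nu\gamma}\D_\lambda h_{\mu\beta}-\D_\alpha h_{\nu\gamma}\D_\beta h_{\mu\lambda}\\
&-\D_\nu h_{\alpha\gamma}\D_\beta h_{\mu\lambda}-\D_\mu h_{\alpha\gamma}\D_\beta h_{\nu\lambda}\big).
\end{align*}
For a $1$--form $\Upsilon$ prescribed below, we will solve
\begin{equation}\label{red}
\mathcal Q(h)_{\mu\nu}-\D'_\mu\Upsilon_\nu-\D'_\nu\Upsilon_\mu=0.
\end{equation}

\subsection{The approximate pulse}
Choose traceless symmetric tensors $\hat e^1,\hat e^2$ on $\mathbb S^2$ with no common zero. We regard them as Cartesian tensors, homogeneous of degree zero, which annihilate $\pa_t$ and $\pa_r$. Choose nonzero $F^1_0,F^2_0\in C_c^\infty(0,\frac14)$ with disjoint supports, and put $F^i_{j+1}(\lambda):=\int_0^\lambda F^i_j$.

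Let $\mathbf P$ be the linearization of $\mathcal Q$ at $h=0$ for the background $\g_K$. On that background, put $\mathbf T:=2\D_{\Lb}+\sdiv\Lb$. Since $v$ is optical, any tensor $B$ satisfies
\begin{equation}\label{wkb}
\mathbf P\big(F(v)B\big)=-F'(v)\,\mathbf TB+F(v)\,\mathbf PB.
\end{equation}
\begin{lem}\label{amp}
For $i=1,2$ there are symmetric tensors $e^i_0\in r^{-1}\hat e^i+\Sy^{-2}$ and $e^i_j\in\Sy^{-2}$, $j\geq1$, such that on Kerr
$$\mathbf Te^i_0=0,\qquad\mathbf Te^i_{j+1}=\mathbf Pe^i_j,\qquad e_0^i(\Lb,\cdot)=0,\qquad|e_0^1|^2_{\g_K}+|e_0^2|^2_{\g_K}\simeq r^{-2}.$$
\end{lem}
\begin{proof}
Put $z=1/r$. By \eqref{kerrinv}, the field $X:=r^2\Lb$ acts on $t$--independent functions as a smooth vector field in $(z,\omega)$, up to $z=0$, with $Xz\simeq1$. We have $\Lb r\in-1+\Sy^{-1}$ and $\sdiv\Lb\in-2/r+\Sy^{-2}$, and the Christoffel symbols lie in $\Sy^{-2}$. Hence
$$\mathbf T(zB)=2z^3(XB+\mathsf MB)$$
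for a matrix $\mathsf M\in\Sy^0$. Also $\mathbf P\Sy^{-1}\subset\Sy^{-3}$. The equations for $re^i_j$ are therefore regular linear ODEs along $X$. We solve them with data $\hat e^i$ at $z=0$ for $j=0$, and with zero data for $j\geq1$.

Since $\D_{\Lb}\Lb=0$, the quantities $re_0^i(\Lb,\cdot)$ and $r^2|e_0^i|^2$ satisfy regular homogeneous linear ODEs. Their values at $z=0$ are $0$ and $|\hat e^i|^2$, which gives the last two claims.
\end{proof}
Define
\begin{align*}
h_0&:=\ep\de\sum_iF^i_0(v/\de)\,e^i_0,& h_\app&:=\ep\sum_i\sum_{j=0}^{N+2}\de^{j+1}F^i_j(v/\de)\,e^i_j,\\
\hat h&:=\ep\de\sum_iF^i_0(v/\de)\,\hat e^i,&\Upsilon&:=\frac1{4r^2}\left(\int_0^v|\pa_v\hat h|^2dv'\right)\xi.
\end{align*}
All four vanish for $v\leq0$. Let $\Err$ be the left side of \eqref{red} evaluated at $h=h_\app$.
\begin{lem}\label{err}
On $\mathcal W$ we have
\begin{equation}\label{err1}
\sum_{|I|\leq N}|Z^I\Err|\les\big(\ep\de^3+C_\de\ep^2+o(1)\big)r^{-\frac{11}4}+C_\de\frac{b_n}r.
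\end{equation}
For $r\geq2$ we also have
\begin{equation}\label{err2}
\sum_{|I|\leq N+1}\big(|Z^I\Ric(\g+h_0)|+|Z^IW(h_0)|\big)\leq C_\de r^{-\frac74}.
\end{equation}
\end{lem}
\begin{proof}
Every bound below is understood with its $Z$ derivatives. For $l=0,1,2$,
\begin{equation}\label{lead}
\pa^lh_\app=r^{-1}\xi^{\otimes l}\otimes\pa_v^l\hat h+O(C_\de\ep r^{-2}),
\end{equation}
and the same holds for $h_0$. Moreover $\pb\pa h_\app=O(C_\de\ep r^{-2})$.

We first treat the linear terms. By \eqref{wkb} the sum telescopes, and
$$\mathbf Ph_\app=\ep\de^{N+3}\sum_iF^i_{N+2}(v/\de)\,\mathbf Pe^i_{N+2}.$$
After at most $N$ derivatives, this is $O(\ep\de^3r^{-3})$. Replacing $\g_K$ by $\g$ adds the term $H^{\alpha\beta}\pa_\alpha\pa_\beta h_\app$, which is $o(1)r^{-11/4}$ by \eqref{nullform}, since $H(\xi,\xi)=0$. It also adds lower order terms of size $C_\de(b_n+o(1)r^{-11/4})r^{-1}$.

In the nonlinear terms, we may replace the metrics by $\m$, the connections by $\pa$, and $\pa^lh_\app$ by the leading term of \eqref{lead}. The error is $O(C_\de\ep^2r^{-11/4})$. For $\m$ we have $|\xi|^2=0$ and $\xi^\alpha\hat h_{\alpha\beta}=0$. So the quasilinear term vanishes, and only the first term of $\mathcal F$ survives. It equals $\frac12r^{-2}|\pa_v\hat h|^2\xi_\mu\xi_\nu$, which is the leading part of $\D'_\mu\Upsilon_\nu+\D'_\nu\Upsilon_\mu$. This proves \eqref{err1}.

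For $r\geq2$ we have $\Ric(\g)=0$. Up to $O(C_\de r^{-7/4})$, both tensors in \eqref{err2} then equal their Minkowskian linearizations evaluated on the leading terms of \eqref{lead}. Each resulting term contains $|\xi|^2$, or a $v$--derivative of $\xi^\alpha\hat h_{\alpha\beta}$ or of $\tr_\m\hat h$, and so vanishes.
\end{proof}

\subsection{Energy estimates}
\begin{prop}\label{semi}
For large $n$, there is a smooth solution $\g'=\g+h_\app+\phi$ of \eqref{EVE} on $\VV$, which extends smoothly by $\g$ to $v\leq0$ and satisfies
\begin{equation}\label{phibd}
|Z^I\phi|\les\ep\de^2r^{-1-\eta},\qquad|I|\leq N-2.
\end{equation}
The functions $t$, $v-f(t)$ and, near the inner boundary of $\VV$, $\frac\si{10}v-r$ have timelike gradients for $\g'$ and increase to the future.
\end{prop}
\begin{proof}
We solve \eqref{red} on $\mathcal W$, with $h=h_\app+\phi$. Put
$$\mathcal E(t):=\sum_{|I|\leq N}\|\pa Z^I\phi\|_{L^2(\mathcal W_t)},\qquad\mathcal G(t):=\sum_{|I|\leq N}\|\pb Z^I\phi\|_{L^2(\mathcal W_t)},$$
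and $\mathcal I(t):=\sum_{|I|\leq N}\|Z^I\Err\|_{L^2(\mathcal W_t)}$. Suppose that $\phi$ vanishes for $v\leq0$. Integration in $r$ and the Sobolev inequality on spheres then give
\begin{equation}\label{sob}
\sum_{|I|\leq N}\|Z^I\phi\|_{L^2(\mathcal W_t)}+\sum_{|I|\leq N-2}\|rZ^I\phi\|_{L^\infty(\mathcal W_t)}\les\mathcal E(t).
\end{equation}
By \eqref{deturck}, the equation for $\phi$ has the form
\begin{equation}\label{phieq}
\g'^{\alpha\beta}\pa_\alpha\pa_\beta\phi=-\Err+B_1\cdot\pa\phi+B_2\cdot\phi+B_3\cdot\pa\phi\cdot\pa\phi.
\end{equation}
Here $B_3$ is a smooth function of $(\g,h_\app,\phi)$. Each term of $B_1$ and $B_2$ is such a function times one or more of $\Gamma$, $\pa\Gamma$, $\pa h_\app$, $\pa^2h_\app$, $\Upsilon$. With their $Z$ derivatives, these factors are $O(\beta)$, where
$$\beta(t):=|t|^{-2}+b_n(t)+C_\de\ep|t|^{-1}.$$

\emph{Step 1. Data on $t=-T$.} Let $U_0$ be the pair induced by $\g+h_0$ on this slice, in the coordinates $x$, cut off to zero between $v=\frac12$ and $v=1$. Let $f_2$ equal $\CC(U_0)$ on $0\leq v\leq\frac12$, and zero elsewhere. It is supported where $h_0$ is. We apply Proposition \ref{solver} with $R=T$, $\UU=\{r\geq T\}$, $K=N$, $f_1=0$ and the first family in \eqref{fam}. The shell has volume $O(T^2)$, so \eqref{Gam} and \eqref{err2} give
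$$\|Y^Iq_0\|_{L^\infty}\les T^{-\frac34},\qquad\|Y^I\dk U_0\|_{L^3}\les T^{-\frac1{12}},\qquad[f_2]_{6/5}\leq C_\de T^{-\frac1{12}}.$$
We obtain vacuum data $U_0+U$ on $0\leq v\leq\frac12$, with $U=(q,k)$ and $[\dk U]_2\leq C_\de T^{-1/12}$.

Set $h_{ij}=(h_0)_{ij}+q_{ij}$ and $h_{0\mu}=(h_0)_{0\mu}$. Determine $\pa_th_{ij}$ from the second fundamental form, and then $\pa_th_{0\mu}$ from $W(h)=\Upsilon$. These are uniformly invertible linear equations for $\pa_th$. By \eqref{err2}, the pair $(\phi,\pa\phi)$ is bounded by $|q|+|\dk U|+C_\de T^{-7/4}$, and likewise after tangential $Z$ derivatives. Higher time derivatives are given by \eqref{phieq}. Since $\eta<\frac1{12}$,
\begin{equation}\label{init}
T^\eta\mathcal E(-T)\leq C_\de T^{\eta-\frac1{12}}=o(1).
\end{equation}

\emph{Step 2. Bootstrap assumption.} Assume that on a time interval starting at $-T$,
\begin{equation}\label{boot}
\mathcal E(t)\leq\ep\de^2|t|^{-\eta}.
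\end{equation}
Then \eqref{phibd} follows from \eqref{sob}, and $|h|\les\ep\de/r$. Since $e^i_0(\Lb,\cdot)=0$ on Kerr, we get $|\g'^{vv}|\les\ep\de r^{-1-\eta}$. On the other hand, $-f'\simeq\de r^{-1-\eta}$, $\g'^{vt}\simeq-1$ and $\g'^{tt}\simeq-1$. Hence $v-f(t)$ has timelike gradient, and $v=f(t)$ is a future spacelike boundary. The solution vanishes for $v\leq0$, because $v=0$ is null for $\g$. Standard local theory for quasilinear wave equations therefore gives a smooth solution for as long as \eqref{boot} holds.

\emph{Step 3. Commutation.} The fields $Z$ are affine, so $[Z,B^{\alpha\beta}\pa_\alpha\pa_\beta]=(\mathcal L_ZB)^{\alpha\beta}\pa_\alpha\pa_\beta$, where $\mathcal L_Z$ is the Lie derivative. Consider $\mathcal L_Z^I\g^{-1}$ with $|I|\geq1$. If $I$ contains a translation, this tensor is $O(\beta)$. Otherwise $I$ consists of rotations, which preserve $\m$ and $v$. The tensor is then $O(r^{-3/4})$ and vanishes on $(\xi,\xi)$, so \eqref{nullform} applies.

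Now consider the terms coming from $\g'^{-1}-\g^{-1}$ and from the right side of \eqref{phieq}. In each product, at most one factor carries more than $N-2$ derivatives of $\phi$. We estimate the highest $\phi$--factor in $L^2$ and the others by \eqref{phibd}. This gives
\begin{equation}\label{comm}
\sum_{|I|\leq N}\|\g'^{\alpha\beta}\pa_\alpha\pa_\beta Z^I\phi\|_{L^2(\mathcal W_t)}\les\beta\mathcal E+|t|^{-\frac34}\mathcal G+\mathcal I.
\end{equation}

\emph{Step 4. Weighted energy.} Let $\psi$ be a component of $Z^I\phi$, with energy-momentum tensor $\mathbb T$ relative to $\g'$. We use the multiplier $-e^{-v}\D't$. The Christoffel symbols of $\g'$ and the deformation tensor of $\D't$ are $O(\beta)$. Differentiating the weight gives the favorable bulk term
$$e^{-v}\,\mathbb T(\D'v,\D't)\geq c|\pb\psi|^2-C|h||\pa\psi|^2,$$
because $\xi$ is null for $\g$. The flux through $v=f(t)$ has the favorable sign. Let $\mathsf E\simeq\mathcal E^2$ be the sum of the resulting energies. By \eqref{comm},
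$$\mathsf E'+c\,\mathcal G^2\leq C\beta\mathsf E+C\big(|t|^{-\frac34}\mathcal G+\mathcal I\big)\mathsf E^{\frac12}.$$
We absorb $\mathcal G$ and put $\mathsf y:=|t|^\eta\mathsf E^{1/2}$. Since $|t|$ decreases in time,
$$\mathsf y'\leq\frac{C_\de\ep-\eta}{|t|}\,\mathsf y+C\big(|t|^{-\frac32}+b_n\big)\mathsf y+C|t|^\eta\mathcal I.$$
The first coefficient is negative for small $\ep$. Gr\"onwall's inequality, \eqref{init} and \eqref{err1} give
$$\mathsf y\les\ep\de^3+C_\de\ep^2+o(1).$$
This improves \eqref{boot}, so the solution exists on all of $\mathcal W$.

\emph{Step 5. The Einstein equations.} Where $|r-1|\leq2\si$ we have $|\Delta|\les\si^2$. There, the squared $\g'$--norm of $d(\frac\si{10}v-r)$ equals
$$\g'^{rr}-\tfrac\si5\g'^{vr}+\tfrac{\si^2}{100}\g'^{vv}\leq C(\si^2+\ep\de)+o(1)-c\si,$$
which is negative by \eqref{par}. Since $\g^{vr}>0$, this function increases to the future. Thus the inner boundary of $\VV$ is also a future spacelike boundary.

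On $\VV$ we have $\Ric(\g)=0$. With $\Xi:=W(h)-\Upsilon$, equation \eqref{red} becomes $2\Ric(\g')_{\mu\nu}=\D'_\mu\Xi_\nu+\D'_\nu\Xi_\mu$. By the Bianchi identity, $\Xi$ solves a homogeneous linear wave equation. It vanishes for $v\leq0$ and on $t=-T$, and the constraints give $\D'\Xi=0$ on $t=-T$. Hence $\Xi=0$ on $\VV$.
\end{proof}

\section{Formation of a trapped surface}\label{sectrap}
Let $S$ be one of the spheres $S_{-1/2,\ell}$ which meet $r=1+\si$. We follow its outgoing normal null geodesics in $\g$ for $v\leq0$, and in $\g'$ afterwards.
\begin{prop}\label{trap}
These geodesics reach $v=\de/4$ without focal points, staying in $r\geq1+\si/2$. They end on a trapped sphere $S_{\rm tr}$. The sphere $S$ is trapping, and
\begin{equation}\label{gain}
\min(|S|,|S_{\rm tr}|)-A(1,a)\gtrsim\si.
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1. Before the pulse.} For $\frac\si2\leq r-1\leq2\si$ we have $\Delta\simeq\si^2$. Write $S$ as $r=r_S(\omega)$. By Lemma \ref{kerr}, $\nabla r_S=-\Delta Q^{-1}\nabla G$, where $\nabla$ is the gradient on $\mathbb S^2$. Hence
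\begin{equation}\label{rS}
\|r_S-1-\si\|_{C^5(\mathbb S^2)}\les\si^2.
\end{equation}
In particular, $r_S-r_+\geq\si/2$. The Kerr cone has expansion $\simeq-1$ here, and its horizon section has area $A(1,a)$. This gives \eqref{gain} for $S$, and shows that the incoming expansion of $S$ is negative. Both facts persist for $\g$ when $n$ is large.

Parametrize the outgoing geodesics $\gamma$ affinely, with $\dot v=1$ on $S$. Let $E_1,E_2$ be parallel orthonormal vectors orthogonal to $\dot\gamma$. The null second fundamental form satisfies
\begin{equation}\label{ric}
\dot\chi_{AB}+(\chi^2)_{AB}=-\mathbf R(E_A,\dot\gamma,E_B,\dot\gamma),\qquad(\tr\chi)^{\cdot}=-|\chi|^2.
\end{equation}
By \eqref{rS}, $S$ is $O(\si)$--close to a section of the Kerr horizon. Along the horizon, $\chi$ vanishes, and so does the curvature term in \eqref{ric}. The horizon generators have $\dot r=0$, and $\dot v=1+O(\si)$ because $\kappa=O(\si)$. In Kerr, our geodesics lie on a level set of $v-2r_*$ (see Appendix \ref{appkerr}), so $r$ changes along them by $O(\si^2)$. Using Lemma \ref{kerr} and smooth dependence for ODEs, we find at $v=0$, for large $n$,
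\begin{equation}\label{entry}
r=1+\si+O(\si^2),\qquad|\dot r|+|\dot v-1|+|\chi|\les\si,\qquad|\tr\chi|\leq C_1\si^2,
\end{equation}
with a universal constant $C_1$.

\emph{Step 2. Inside the pulse.} For $r\leq2$, Proposition \ref{semi} gives
$$|h|\les\ep\de,\qquad|\pa h|\les\ep,\qquad\pa^2h=\xi\otimes\xi\otimes h''+O(\ep),\qquad h'':=\frac\ep\de\sum_i(F_0^i)''(v/\de)\,e_0^i.$$
The Christoffel symbols differ from those of Kerr by $O(\ep)$, and the affine length is $O(\de)$. So $(\gamma,\dot\gamma,E_A)$ differs by $O(\ep\de)$ from its Kerr evolution. By \eqref{par}, the geodesic reaches $v=\de/4$ within $r\geq1+\si/2$, and stays $O(\si)$--close to a horizon generator with its frame.

The second order part of the change in $\mathbf R_{\mu\alpha\nu\beta}$ is
$$\tfrac12\big(\pa_\alpha\pa_\nu h_{\mu\beta}+\pa_\mu\pa_\beta h_{\alpha\nu}-\pa_\mu\pa_\nu h_{\alpha\beta}-\pa_\alpha\pa_\beta h_{\mu\nu}\big).$$
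With $\bar E_A:=\dot vE_A-(E_Av)\dot\gamma$, it follows that
$$\mathbf R(E_A,\dot\gamma,E_B,\dot\gamma)=-\tfrac12h''(\bar E_A,\bar E_B)+O(\ep).$$
The vectors $\bar E_A$ are orthogonal, have length $\dot v$, and are tangent to the incoming cone. Let $\mathsf e^i_{AB}$ be the value of $\dot v^{-1}e_0^i(\bar E_A,\bar E_B)$ at $v=0$. Since $e_0^i(\Lb,\cdot)=0$, these components determine $|e_0^i|^2_{\g_K}$, and Lemma \ref{amp} gives $|\mathsf e^1|+|\mathsf e^2|\simeq1$ on every geodesic. The components vary by $O(\de)$ across the pulse. Hence
$$\dot\chi+\chi^2=\frac{\ep\dot v}{2\de}\sum_i(F_0^i)''(v/\de)\,\mathsf e^i+O(\ep).$$
Integrating from \eqref{entry}, we obtain
$$\chi=\frac\ep2\sum_i(F_0^i)'(v/\de)\,\mathsf e^i+O(\si).$$
In particular, there is no focal point.

\emph{Step 3. Focusing.} The two profiles have disjoint supports, and $\si^2\leq\ep^2\de$. For small $\de$, the integral of $|\chi|^2$ across the pulse is therefore at least $c_2\ep^2\de$, with $c_2>0$ universal. Fix $c_1\leq1$ with $C_1c_1^2\leq c_2/2$. By \eqref{ric} and \eqref{entry}, at $v=\de/4$ we have
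$$\tr\chi\leq C_1\si^2-c_2\ep^2\de<0.$$
Thus $S$ is trapping. Throughout we have $|\tr\chi|\les\ep^2\de\ll\si$, which gives \eqref{gain} for $S_{\rm tr}$.

Finally, $\g'$ is $C_\de\ep$--close to $\g_K$ in $C^5$ along these geodesics. So $S_{\rm tr}$ is $C_\de\ep$--close in $C^2$ to the horizon section of the Kerr cone $v=\de/4$. Its incoming expansion is negative by Lemma \ref{kerr}.
\end{proof}

\section{Construction of the initial data}\label{secdata}
We now finish the proof of Theorem \ref{M1}. From here on, $\g$ is again the original metric. Constants written $C_\Lambda$ depend only on $s$, $\de$ and $\Lambda$. Other implicit constants may depend on $\Psi$; they will only multiply quantities that tend to zero.

\subsection{The shell}
\begin{lem}\label{shell}
Let $\iota:y\mapsto(t,x)$ be the inclusion of the shell. For large $n$, the quantities $\pa\iota$ and $\nu$, together with their first $N$ derivatives, are bounded by $C_\Lambda$. Moreover, $\int_{\Sigma\cap\mathcal D_n}r^{-2}dy\leq C_\Lambda$.
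\end{lem}
\begin{proof}
On the shell, $\g-\m$, $\bar g-e$ and $k$ tend to zero with their derivatives. By (K3), $\nu(t)\leq\Lambda^2+o(1)$. This bounds $\nu$ and the almost orthonormal vectors $\pa_i\iota$ orthogonal to it. The Gauss--Weingarten equations express $\pa^2\iota$ and $\pa\nu$ through these vectors, $k$ and the two sets of Christoffel symbols. By induction, all higher derivatives are $o(1)$.

Each level sphere of $v$ in $\Sigma$ lies in a Minkowski cone, so the metric induced on it by $\m$ is $r^2d\omega^2$. This is comparable to the metric induced by $\bar g$. Thus $\omega$ is a local diffeomorphism from the sphere to $\mathbb S^2$, hence a diffeomorphism, and the integral of $r^{-2}$ over the sphere is $4\pi+o(1)$. Since $v$ is optical, $|dv|_{\bar g}=\nu(v)\geq C_\Lambda^{-1}$. The coarea formula gives the last claim.
\end{proof}

\subsection{The perturbed data}
Let $U_1$ be the change in the data on $\Sigma$ when $\g$ is replaced by $\g+h_0$. It is supported in $0<v<\de/4$. Let $U_2$ be the further change when $\g+h_0$ is replaced by $\g'$, multiplied by a cutoff which equals $1$ for $v\leq\frac58\de$ and $0$ for $v\geq\frac{11}{16}\de$. By Lemma \ref{shell} and \eqref{phibd}, for $|\alpha|\leq s+1$,
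$$|\pa^\alpha U_1|\leq C_\Lambda\ep r^{-1},\qquad|\pa^\alpha U_2|\les T^{-1-\eta}.$$
With Lemma \ref{shell}, this gives $\|U_1\|_s\leq C_\Lambda\ep$ and $\|U_2\|_s=o(1)$.

Put $U_0:=\Psi+U_1+U_2$. The error $\CC(U_0)$ is supported in $\frac58\de\leq v\leq\frac{11}{16}\de$. By \eqref{conform}, it equals $\pa f_1+f_2$, where
\begin{align*}
\pa f_1&=\mathcal LU_2+\pa\big(\mathcal A(U_0)-\mathcal A(\Psi+U_1)\big),\\
f_2&=\CC(\Psi+U_1)+\mathcal B(U_0)-\mathcal B(\Psi+U_1).
\end{align*}
Here $f_1$ and $f_2$ are supported in the shell, whose volume is $O(T^2)$. The term $\CC(\Psi+U_1)$ consists of components of the Einstein tensor of $\g+h_0$, so \eqref{err2} applies to it. With $s$ derivatives, we have $f_1=O(T^{-1-\eta})$ and $f_2=O(T^{-7/4})$.

We apply Proposition \ref{solver} with $R=T$, $K=s$ and the second family in \eqref{fam}. The region $\UU$ is the closed exterior of the sphere $\Sigma\cap\{v=\de/2\}$. It is admissible by (K3) and Lemma \ref{shell}, with $C_0$ independent of $n$. The hypotheses hold for large $n$, since
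$$\|Y^Iq_0\|_{L^\infty(\UU)}+\|Y^I\dk U_0\|_{L^3(\UU)}\les T^{-\frac13},\qquad[f_1]_2+[f_2]_{6/5}\les T^{-\eta}.$$
We obtain a correction $U$ with $\|U\|_s=o(1)$. Then $\Psi^{(n)}:=U_0+U$ belongs to $\MM$ and satisfies the first two conclusions of Theorem \ref{M1}.

\subsection{Their development}
Let $\Sigma_{\rm ext}$ be the closed exterior of $\Sigma\cap\{v=0\}$, and put
$$\mathcal P:=J^+(\Sigma)\setminus J^+(\Sigma_{\rm ext}).$$
By (K4), a point of $\mathcal D_n\cap J^+(\Sigma)$ with $v<0$ lies in $\mathcal P$. A point of $\VV\cap J^+(\Sigma)$ does not, since its generator comes from $\Sigma_{\rm ext}$. Let
$$\VV':=J^+(\Sigma)\cap\left\{t<-r_0,\ \ 0\leq v<f(t)-\tfrac\de2,\ \ r>1+\tfrac\si{10}(2+v)\right\}.$$
The set $\mathcal P\cup\VV'$ is open in $J^+(\Sigma)$. It carries a smooth vacuum metric, equal to $\g$ on $\mathcal P$ and to $\g'$ on $\VV'$. Since $v<\de/2$ on $\VV'$, this metric induces $\Psi^{(n)}$ on its trace on $\Sigma$.

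By the last statement of Proposition \ref{semi}, a past-inextendible causal curve from $\VV'$ either reaches $\Sigma$ or enters $\mathcal P$. In the second case it stays in $\mathcal P$, and again reaches $\Sigma$. So $\mathcal P\cup\VV'$ is a future development of an open part of $\Psi^{(n)}$, and it embeds in the maximal one. It contains $S$, $S_{\rm tr}$ and the geodesics joining them.

\subsection{The barrier}
Let $\NN_0$ be the part of the cone $v=-\frac12$ between $S$ and $\Sigma$. Parametrize it by $(\lambda,\omega)\in[0,1]\times\mathbb S^2$, with the generators as fibers. Let $\gamma_\lambda$ be the metric on its sections, and let $d\mu_0$ be the area form of $S$.

The cone has negative expansion, by (K2) for large $r$ and by (K1) and Lemma \ref{kerr} elsewhere. So $\det\gamma_\lambda$ increases with $\lambda$. Comparing with Kerr on $r\leq R'$, for arbitrarily large fixed $R'$, we also get
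\begin{equation}\label{ratio}
\sup_{\mathbb S^2}\frac{\det\gamma_0}{\det\gamma_1}=o(1).
\end{equation}

We now tilt the cone. Put $\psi:=r-r_S(\omega)$. By \eqref{rS}, we have $\Lb\psi<0$ on the compact set
$$\mathcal K:=\mathcal D_n\cap J^+(\Sigma)\cap\left\{r\geq1+\tfrac\si{10}(2+v)\right\}.$$
For small $\theta>0$, chosen after $n$, the squared norm of $d(v-\theta\psi)$ is $2\theta\Lb\psi+O(\theta^2)<0$ on $\mathcal K$. Define
$$\NN:=\mathcal K\cap\left\{v-\theta\psi=-\tfrac12,\ \psi\geq0\right\}.$$
This is a spacelike hypersurface from $S$ to a radial graph in $\Sigma$. It lies in $-\frac12\leq v\leq-\frac14$, hence in $\mathcal P$.

By (K4), a causal curve between two points of $\NN$ has $-\frac12\leq v\leq-\frac14$ throughout. It could leave $\mathcal K$ only through the inner boundary. That is a future spacelike boundary, by the computation in Step 5 of Proposition \ref{semi}, so the curve could not return. It therefore stays in $\mathcal K$, where $v-\theta\psi$ increases strictly. Thus $\NN$ is acausal. The same holds in the development of $\Psi^{(n)}$, since causal pasts of points of $\mathcal P$ within $J^+(\Sigma)$ are unchanged. This proves (B1).

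Parametrize $\NN$ by an $O(\theta)$ perturbation of the parametrization of $\NN_0$. Its metric $\mathsf q$ satisfies, with constants depending on $n$,
$$\mathsf q_{\lambda\lambda}\simeq\theta,\qquad\mathsf q_{\lambda A}=O(\theta),\qquad\mathsf q_{AB}=(\gamma_\lambda)_{AB}+O(\theta).$$
The first relation holds because $\pa_\lambda=-c\Lb+O(\theta)$ with $c>0$, so that $\mathsf q_{\lambda\lambda}=2c\,\pa_\lambda v+O(\theta^2)=2c\theta\,\pa_\lambda\psi+O(\theta^2)$. The largest value of $\pi_1^*d\mu_0$ on orthonormal pairs at a point is
$$\left(\frac{\det\gamma_0}{\det(\mathsf q_{AB}-\mathsf q_{\lambda A}\mathsf q_{\lambda B}/\mathsf q_{\lambda\lambda})}\right)^{\frac12}\leq1+O(\theta).$$
By (K3), radial projection onto the graph has a Lipschitz constant independent of $n$. Choose $\theta=\theta_n$ small enough. Using \eqref{ratio}, we find $\mathcal J_1\leq1+o(1)$ and $\mathcal J_2=o(1)$ for the form $d\mu_0$. Hence (B2) holds for some $d\mu=(1-o(1))d\mu_0$.

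Since $\si=c_1\de^{1/2}\ep$, the estimate \eqref{gain} now gives the third conclusion of Theorem \ref{M1} for large $n$, with $c_*$ depending only on $s$ and $\Lambda$.\qed

\section{Properties of barriers}\label{secbar}
Given a barrier, let $\mathcal K_0$ be the compact set formed by $\NN$ and the segments $[0,\lambda_0]$ of the normal null geodesics of $S$.

\subsection{Proof of Theorem \ref{M2}}
Let $\Psi$ have a barrier, and let $\Psi_j\to\Psi$. We use Cauchy stability \cite[Section 7.6]{HE}, \cite[Chapter 15]{Ri}. For large $j$, a fixed neighborhood of the compact set $J^-(\mathcal K_0)\cap J^+(\Sigma)$ embeds in the development of $\Psi_j$, by a map which is the identity on $\Sigma$, and the pulled-back metrics $\g_j$ converge to $\g$ in $C^2$.

Geodesics and Jacobi fields converge, so $S$ remains trapping. The hypersurface $\NN$ remains spacelike, and $\mathcal J_1$ converges. So does $\mathcal J_2$, because the initial metrics converge uniformly.

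It remains to check acausality. Suppose that, for infinitely many $j$, a nontrivial $\g_j$--causal curve joins two points of $\NN$. By the limit curve lemma, these curves eventually stay in the chosen neighborhood, and a subsequence converges to a $\g$--causal curve with endpoints on $\NN$. Since $\NN$ is acausal for $\g$, the limit is a point. Near that point, a defining function of $\NN$ has timelike gradient for every $\g_j$ with $j$ large. This is a contradiction.\qed

\subsection{Proof of Theorem \ref{M3}}
Fix $\ell_1\in\mathbb R$, and let $S':=S_{0,\ell_1}\subset\mathcal D_n$. Let $\underline H$ be the part of the cone $v=0$ with $r_*\geq\ell_1$. Every point of $\underline H\cap J^+(\Sigma)$ lies in the future of $\underline H\cap\Sigma$, and this sphere eventually avoids the compact set $J^-(\mathcal K_0)\cap\Sigma$. So for large $n$, $\underline H$ is disjoint from $\mathcal K_0$, and $\underline H\cap\Sigma$ lies outside the graph $\{1\}\times\mathbb S^2$.

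Choose $\ell_2$ so that $r\approx\frac34T_n$ on $S_{0,\ell_2}$. This sphere lies strictly in the past of $\Sigma$. By (K1), (K2) and Lemma \ref{kerr}, we have $\tr\chi>0$ on $S_{0,\ell}$ for all $\ell\in[\ell_1,\ell_2]$, if $n$ is large.

\emph{Step 1. $S$ is disjoint from $J^-(S')$.} Otherwise there is a largest $\ell\in[\ell_1,\ell_2)$ for which $S_{0,\ell}$ meets the closed set $J^+(S)$, say at $p$. By maximality, $S_{0,\ell}$ does not meet $I^+(S)$. So $p$ is joined to $S$ by a null geodesic $\gamma$ which is normal to both spheres and has no focal point of either in its interior. It is not a generator of $\underline H$, again by maximality. Hence it arrives along the outgoing normal of $S_{0,\ell}$. Since $p\notin\mathcal K_0$, it extends beyond $\lambda_0$.

Consider a point of $\gamma$ shortly before $p$. There, the null hypersurface issuing from $S$ is smooth, and has negative expansion by Raychaudhuri's equation. The null hypersurface arriving at $S_{0,\ell}$ is smooth and has positive expansion. The second does not enter $I^+(S)$, so it touches the first from the past side. Comparing second fundamental forms, its expansion is at most that of the first. This is a contradiction.

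\emph{Step 2. A covering property.} For $\omega\in\mathbb S^2$, follow the fiber of $\NN$ from $S$ to $\Sigma$, and then go radially outward. This path starts outside the closed set $J^-(S')$, and it reaches $\underline H\cap\Sigma\subset J^-(S')$. Let $p$ be its first point in $J^-(S')$. Then $p\in\pa J^-(S')$, so $p$ lies on a past normal null geodesic of $S'$, with no focal point before $p$.

This geodesic is not a generator of $\underline H$. Indeed, $\NN$ misses $\underline H$, and the points of the radial ray just before $\underline H$ already lie in $I^-(\underline H)\subset J^-(S')$. So it belongs to the family leaving $S'$ in the direction $-L$, where $L$ is the outgoing normal. Along this family the expansion starts negative. By Raychaudhuri's equation, the area element decreases up to the first focal point.

\emph{Step 3. The area formula.} Each geodesic of this family meets $\NN$ at most once and $\Sigma$ at most once, and does so transversally. Let $O_1\subset S'$ be the set of points whose geodesic meets $\NN$ with no earlier focal point. Define $O_2$ in the same way for the domain of $\pi_2$. The intersection maps $\Phi_i$ on $O_i$ are locally restrictions of smooth maps, and their area Jacobians are at most $1$. By Step 2, the sets $\pi_i\Phi_i(O_i)$ cover $\mathbb S^2$. Therefore
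$$A\leq\sum_{i=1}^2\int_{O_i}|\Phi_i^*\pi_i^*d\mu|\leq(\mathcal J_1+\mathcal J_2)|S'|\leq|S'|.$$
Letting $n\to\infty$, and then $\ell_1\to-\infty$, we obtain $A\leq A(M,a)$.\qed

\appendix
\section{Proof of Lemma \ref{kerr}}\label{appkerr}
With azimuthal angle $\varphi$, the inverse metric in ingoing Kerr coordinates is
\begin{equation}\label{kerrinv}
\rho^2\g_K^{-1}=\Delta\pa_r^2+2(r^2+a^2)\pa_r\pa_V+2a\pa_r\pa_\varphi+2a\pa_V\pa_\varphi+a^2\sin^2\vartheta\,\pa_V^2+g_{\mathbb S^2}^{-1}.
\end{equation}
For axisymmetric $G$, the eikonal equation is
$$\Delta G_r^2+2(r^2+a^2)G_r+|\nabla G|^2+a^2\sin^2\vartheta=0.$$
In the variable $z=1/r$, this equation is smooth and $z=0$ is noncharacteristic. We prescribe $G=0$ there.

On the characteristic which starts at polar angle $\vartheta_*$, the quantity $|\nabla G|^2+a^2\sin^2\vartheta$ is constant and equals $a^2\sin^2\vartheta_*$. Thus $Q=\Delta G_r+r^2+a^2$ satisfies
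$$Q^2=(r^2+a^2)^2-a^2\Delta\sin^2\vartheta_*.$$
With the parameter $\lambda=\int_r^\infty Q^{-1}dr$, the characteristic solves
$$\vartheta''=-a^2\sin\vartheta\cos\vartheta,\qquad\vartheta(0)=\vartheta_*,\quad\vartheta'(0)=0.$$

Let $r\geq1$. Then $\Delta\leq(r-1)^2\leq r^4/16$ and $|\Delta|\leq r^2$. Consequently
$$Q\geq0.96\,r^2,\qquad\lambda\leq1.05,\qquad|\vartheta'|\leq0.53,\qquad\left|\frac{\pa\lambda}{\pa\vartheta_*}\right|\leq\int_1^\infty\frac{|\Delta|}{2Q^3}dr\leq0.19.$$
At fixed $\lambda$, the function $\Theta=\pa\vartheta/\pa\vartheta_*$ solves $\Theta''=-a^2\cos(2\vartheta)\Theta$, with $\Theta(0)=1$ and $\Theta'(0)=0$. Sturm comparison gives $\Theta\geq\cos\lambda\geq0.49$. At fixed $r$, it follows that
$$\frac{\pa\vartheta}{\pa\vartheta_*}\geq0.49-0.53\cdot0.19>0.$$
The characteristic map of $\mathbb S^2$ is smooth and axisymmetric, and it fixes the poles. It is therefore a diffeomorphism for every $r\geq1$. By compactness in $a$, this persists for $r\geq r_0$, for some $r_0<1$. So $G\in\Sy^{-1}$ exists on that range. The first statement follows from \eqref{kerrinv} and $\rho^2\g_K^{tt}=\Delta-2Q<0$.

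We have $\sdiv\Lb=-2/r+O(r^{-2})$. By Raychaudhuri's equation, this expansion does not increase as $r$ decreases along a generator. It is thus negative everywhere, and the second statement follows by compactness.

Finally, $v=t_{BL}+r_*$, where $t_{BL}$ is Boyer--Lindquist time, and $\pa_rr_*=Q/\Delta$ by the formula for $Q$. The Boyer--Lindquist reflection in time and azimuth shows that $u=t_{BL}-r_*=v-2r_*$ is also optical. It also shows that the expansion of $-\D u$ on $S_{v,\ell}$ equals $-\sdiv\Lb\simeq r^{-1}$. Since
$$(-\D u)v=2|dr_*|^2\geq\frac{2Q^2}{\rho^2\Delta},$$
normalizing by $Lv=1$ gives $0<\tr\chi\les\Delta r^{-3}$.\qed

\begin{thebibliography}{99}\small
\bibitem{Al} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001).
\bibitem{An} X. An, \emph{A scale-critical trapped surface formation criterion: a new proof via signature for decay rates}, Ann. PDE 8 (2022).
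\bibitem{AL} X. An and J. Luk, \emph{Trapped surfaces in vacuum arising dynamically from mild incoming radiation}, Adv. Theor. Math. Phys. 21 (2017).
\bibitem{AKU} Y. Angelopoulos, C. Kehle and R. Unger, \emph{The moduli space of dynamical spherically symmetric black hole spacetimes and the extremal threshold}, arXiv:2603.10378.
\bibitem{Ar} S. Aretakis, \emph{Horizon instability of extremal black holes}, Adv. Theor. Math. Phys. 19 (2015).
\bibitem{BCH} J. Bardeen, B. Carter and S. Hawking, \emph{The four laws of black hole mechanics}, Comm. Math. Phys. 31 (1973).
\bibitem{Chr} D. Christodoulou, \emph{The formation of black holes in general relativity}, EMS, 2009.
\bibitem{CGRS} J. Crump, M. Gadioux, H. Reall and J. Santos, \emph{Violation of the third law of black hole mechanics in vacuum gravity}, arXiv:2601.20955.
\bibitem{Cz} S. Czimek, \emph{Characteristic gluing to extremal Kerr horizons and the third law of black hole thermodynamics in vacuum}, arXiv:2610.35836.
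\bibitem{Da} M. Dafermos, \emph{The stability problem for extremal black holes}, Gen. Relativ. Gravit. 57 (2025), 60.
\bibitem{DHRT} M. Dafermos, G. Holzegel, I. Rodnianski and M. Taylor, \emph{The non-linear stability of the Schwarzschild family of black holes}, arXiv:2104.08222.
\bibitem{EW} N. Engelhardt and A. Wall, \emph{Decoding the apparent horizon: coarse-grained holographic entropy}, Phys. Rev. Lett. 121 (2018).
\bibitem{Fr} F. G. Friedlander, \emph{The wave equation on a curved space-time}, Cambridge Univ. Press, 1975.
\bibitem{Ga} D. Gajic, \emph{Azimuthal instabilities on extremal Kerr}, arXiv:2302.06636.
\bibitem{HE} S. Hawking and G. Ellis, \emph{The large scale structure of space-time}, Cambridge Univ. Press, 1973.
\bibitem{Hintz} P. Hintz, \emph{Nonlinear stability of subextremal Kerr black holes}, arXiv:2606.28253.
\bibitem{Hu} C. Huneau, \emph{Stability in exponential time of Minkowski space-time with a translation space-like Killing field}, Ann. PDE 2 (2016).
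\bibitem{Is} W. Israel, \emph{Third law of black-hole dynamics: a formulation and proof}, Phys. Rev. Lett. 57 (1986).
\bibitem{KU} C. Kehle and R. Unger, \emph{Gravitational collapse to extremal black holes and the third law of black hole thermodynamics}, arXiv:2211.15742.
\bibitem{KU2} C. Kehle and R. Unger, \emph{Extremal black hole formation as a critical phenomenon}, arXiv:2402.10190.
\bibitem{KR} S. Klainerman and I. Rodnianski, \emph{On the formation of trapped surfaces}, Acta Math. 208 (2012).
\bibitem{KS} S. Klainerman and J. Szeftel, \emph{Kerr stability for small angular momentum}, Pure Appl. Math. Q. 19 (2023).
\bibitem{LR} H. Lindblad and I. Rodnianski, \emph{The global stability of Minkowski space-time in harmonic gauge}, Ann. of Math. 171 (2010).
\bibitem{MOT} Y. Mao, S.-J. Oh and Z. Tao, \emph{Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties}, arXiv:2308.13031.
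\bibitem{MT} Y. Mao and Z. Tao, \emph{Localized initial data for Einstein equations}, arXiv:2210.09437.
\bibitem{MRT} K. Murata, H. Reall and N. Tanahashi, \emph{What happens at the horizon(s) of an extreme black hole?}, Class. Quantum Grav. 30 (2013).
\bibitem{PI} F. Pretorius and W. Israel, \emph{Quasi-spherical light cones of the Kerr geometry}, Class. Quantum Grav. 15 (1998).
\bibitem{Ri} H. Ringstr\"om, \emph{The Cauchy problem in general relativity}, EMS, 2009.
\bibitem{SW} D. Shen and J. Wan, \emph{Formation of trapped surfaces for the Einstein--Maxwell--charged scalar field system}, arXiv preprint, April 2025.
\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).
\bibitem{St} E. M. Stein, \emph{Note on singular integrals}, Proc. Amer. Math. Soc. 8 (1957).
\bibitem{StW} E. M. Stein and G. Weiss, \emph{Fractional integrals on $n$-dimensional Euclidean space}, J. Math. Mech. 7 (1958).
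\bibitem{Sz} J. Szeftel, \emph{Kerr stability in the full subextremal range}, arXiv:2609.40068.
\end{thebibliography}
\end{document}
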